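\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cr}{\mathrm{C}^*_{\mathrm r}}
\newcommand{\Qu}{\mathrm{Q}_{\mathrm u}}
\newcommand{\cH}{\mathcal{H}}

\title[The von Neumann--Day problem for Roe coronas]
{Group approximation and coarse geometry:\\ the von Neumann--Day problem for Roe coronas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an alternative for a disjoint union $X$ of finite graphs of bounded degree: either $X$ has property A and its uniform Roe corona is nuclear, or the corona contains the reduced $\mathrm{C}^*$-algebra of the free group. For finite marked groups, the second case occurs exactly when the Cayley boundary has a non-amenable member. If $X$ is an expander, for instance if it has geometric property (T), then the free generators can be taken to be permutations of bounded displacement, which converge strongly off the constant functions. The alternative rests on a dimension-free strong convergence theorem, which we derive from the solution of the Kadison--Singer problem.
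\end{abstract}

\maketitle

\section{Introduction}

In 1929, J.~von Neumann observed that a group containing the free group $F_2$ is not amenable. The converse, known as the von Neumann--Day problem, was refuted by A.~Olshanskii \cite{Ol}. It becomes true when the word `subgroup' is relaxed, as K.~Whyte \cite{Wh} showed in geometry and D.~Gaboriau and R.~Lyons \cite{GL} in ergodic theory.

For a disjoint union $X=\bigsqcup_m X^{(m)}$ of finite graphs of bounded degree, the role of amenability is played by Yu's \textit{property} A. When the $X^{(m)}$ are Cayley graphs of finite $k$-marked groups $G^{(m)}$, the analogy is exact. Mimura and Sako \cite{MS} proved that $X$ has property A if and only if every group in the \textit{Cayley boundary} of $\{G^{(m)}\}_m$ is amenable. At the other extreme, Mimura, Ozawa, Sako and Suzuki \cite{MOSS} proved that $X$ has \textit{geometric property} (T) of Willett--Yu \cite{WY} if and only if every group in the boundary has Kazhdan's property (T).

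The operator algebra that records the behavior of $X$ at infinity is the \textit{uniform Roe corona} $\Qu[X]$, and it is nuclear when $X$ has property A \cite{STY}. It is natural to ask whether the free group accounts for every failure of property A, in the form of its reduced algebra $\Cr(F_2)$. A free subgroup of a boundary group is not enough for this. It gives operators that look free on large balls, but the norm in the corona also sees vectors that are spread over all of $X^{(m)}$. These produce \textit{ghosts}, such as the Kazhdan projection, and ghosts are present whenever property A fails \cite{RW}. What is needed is \textit{strong convergence} to the regular representation. This was first achieved by Haagerup and Thorbj{\o}rnsen \cite{HT} with random matrices, and for random permutations by Bordenave and Collins \cite{BC}. Neither model respects the geometry of a given space.

We show that strong convergence can be achieved inside every $X$ without property A. The terms used below are defined in Section~\ref{sec:prelim}.

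\begin{theorem}\label{thm:main}
Let $X=\bigsqcup_m X^{(m)}$ be a disjoint union of finite connected graphs of uniformly bounded degree. The following conditions are equivalent.
\begin{enumerate}
\item\label{c:A} The space $X$ does not have property $\mathrm A$.
\item\label{c:girth} Along a subsequence, there are actions of $F_2$ on nonempty subsets of $X^{(m)}$ whose displacement is bounded and whose girth tends to infinity.
\item\label{c:embed} The $\mathrm{C}^*$-algebra $\Cr(F_2)$ embeds into $\Qu[X]$.
\end{enumerate}
\end{theorem}

Together with \cite{MS}, this gives the following.

\begin{corollary}\label{cor:cayley}
Let $X$ be the disjoint union of the Cayley graphs of finite $k$-marked groups $G^{(m)}$. If every group in the Cayley boundary is amenable, then $\Qu[X]$ is nuclear. Otherwise, $\Qu[X]$ contains $\Cr(F_2)$.
\end{corollary}

No boundary group is required to have a free subgroup. The main step is $(\ref{c:girth})\Rightarrow(\ref{c:embed})$, which follows from the next theorem. From now on,
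\[
\Gamma=F_k*(\mathbb Z/2)^{*l},\qquad d=2k+l\ge3 ,
\]
and $\lambda$ is the regular representation of $\Gamma$. A \textit{twist} of an action is obtained by multiplying the entries of its permutation matrices by complex numbers of modulus one.

\begin{theorem}\label{thm:twist}
Let $\tau_m$ be actions of $\Gamma$ on finite sets, with girth tending to infinity. Then there are twists $\sigma_m$ of $\tau_m$ such that $\|\sigma_m(a)\|\to\|\lambda(a)\|$ for every $a\in\C[\Gamma]$.
\end{theorem}

The closest earlier results are of two kinds. Marcus, Spielman and Srivastava \cite{MSS1} bound the adjacency operator of a suitable signing of any graph, but only from one side. Mohanty, O'Donnell and Paredes \cite{MOP} and O'Donnell and Wu \cite{OW} obtain two-sided bounds, the latter for general polynomials, from random signs. They need short cycles to be rare up to a radius that grows like a power of $\log\log$ of the number of vertices. Theorem~\ref{thm:twist} assumes no relation between girth and size. This is essential for Theorem~\ref{thm:main}, since the failure of property A provides none.

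For expanders, neither a twist nor a passage to subsets is needed. We write $\ell_2^0$ for the orthogonal complement of the constant functions.

\begin{theorem}\label{thm:expander}
Let $\{X^{(m)}\}_m$ be an expander sequence and $n_m=\sharp X^{(m)}$. If $l>0$, assume that all $n_m$ are even. Then there are $c>0$ and, for all large $m$, actions $\sigma_m$ of $\Gamma$ on $X^{(m)}$ with bounded displacement and girth at least $c\log n_m$, such that
\[
\big\|\sigma_m(a)|_{\ell_2^0(X^{(m)})}\big\|\longrightarrow\|\lambda(a)\|\qquad\text{for every }a\in\C[\Gamma].
\]
In particular, $\sigma(\Gamma)$ generates a copy of $\C\oplus\Cr(\Gamma)$ in $\Qu[X]$. Moreover, the nontrivial eigenvalues of the $d$-regular Schreier graph of $\sigma_m$ have absolute value at most $2\sqrt{d-1}+O\big((\log\log n_m)^2/\log n_m\big)$.
\end{theorem}

Sequences with geometric property (T) are expanders, and sequences of large girth never have geometric property (T) \cite{WYII}. Nevertheless, by Theorem~\ref{thm:expander}, every sequence of the first kind contains one of the second kind in a bounded power, on the same vertices, with asymptotically optimal spectrum. Spanning subgraphs of large girth in powers of expanders were found by Kun \cite{Kun}. Benjamini, Fraczyk and Kun \cite{BFK} made them expanders, with non-optimal constants. The purely combinatorial parts of this paper, Propositions~\ref{prop:girth} and~\ref{prop:skeleton}, follow their ideas. The control of operator norms is the new part.

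Theorem~\ref{thm:twist} is proved in Section~\ref{sec:twist}, Theorem~\ref{thm:main} in Section~\ref{sec:A}, and Theorem~\ref{thm:expander} in Section~\ref{sec:expander}. The last of these is independent of the other two. Section~\ref{sec:remarks} contains further consequences and describes what is left open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Uniform Roe corona and property A}
Let $X=\bigsqcup_m X^{(m)}$ be as in Theorem~\ref{thm:main}, with all degrees at most $D$. Distinct components are at infinite distance. The uniform Roe algebra is the norm closure in $\prod_m\mathbb B(\ell_2(X^{(m)}))$ of the bounded sequences of matrices with uniformly bounded propagation. The \textit{corona} $\Qu[X]$ is its quotient by the sequences that tend to zero. Thus $\|(y_m)_m\|=\limsup_m\|y_m\|$ in $\Qu[X]$. The coarse disjoint union has the same corona.

We use property A only through the following two results.

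\begin{theorem}[Skandalis--Tu--Yu \cite{STY}]\label{thm:STY}
If $X$ has property $\mathrm A$, then its uniform Roe algebra is nuclear, and hence so is $\Qu[X]$.
\end{theorem}

\begin{theorem}[Elek \cite{El}]\label{thm:Elek}
Suppose that $X$ does not have property $\mathrm A$. Then there is $\epsilon\in(0,1)$ with the following property. For every $K$ there is a nonempty finite subgraph $L\subset X$ in which every vertex set $U$ with $\sharp U\le K$ has at least $\epsilon\,\sharp U$ boundary edges.
\end{theorem}

This is the contrapositive of the statement that uniform local amenability implies property A.

\subsection{Actions and twists}
Let $S$ be the standard symmetric generating set of $\Gamma$, so that $\sharp S=d$ and the Cayley graph is a tree. Write $|g|$ for the word length. For $a\in\C[\Gamma]$, let $\|a\|_1$ and $\|a\|_2$ be the usual norms, and put $\mathrm{Lip}(a)=\sum_g|a(g)|\,|g|$.

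Let $\tau$ be an action of $\Gamma$ on a finite set $V$. Its \textit{girth} is the least length of a nontrivial element that has a fixed point. If $V$ is a subset of a graph, the \textit{displacement} of $\tau$ is the largest distance between $x$ and $\tau(s)x$, for $x\in V$ and $s\in S$. The oriented edges of the Schreier graph are the pairs $(s,x)\in S\times V$, and the reverse of $(s,x)$ is $(s^{-1},\tau(s)x)$.

\begin{definition}
Let $\theta$ be a function of modulus one on the oriented edges, taking conjugate values on mutually reverse edges. The unitary representation $\sigma$ of $\Gamma$ on $\ell_2(V)$ given by $\sigma(s)\delta_x=\theta(s,x)\delta_{\tau(s)x}$ is called a \textit{twist} of $\tau$.
\end{definition}

\begin{lemma}\label{lem:local}
Let $\sigma_m$ be twists of actions whose girth tends to infinity, and let $a\in\C[\Gamma]$. For large $m$, one has $\|\sigma_m(a)\delta_x\|=\|a\|_2$ for every $x$. Consequently, $\liminf_m\|\sigma_m(a)\|\ge\|\lambda(a)\|$.
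\end{lemma}

\begin{proof}
For large $m$, the vectors $\sigma_m(g)\delta_x$ with $g\in\operatorname{supp}a$ are orthonormal. For the second assertion, test $\sigma_m(a)$ on the vectors $\sigma_m(b)\delta_x$ with $b\in\C[\Gamma]$.
\end{proof}

A unitary representation $\pi$ is \textit{tempered} if $\|\pi(a)\|\le\|\lambda(a)\|$ for all $a$. By Fell's absorption principle, the tensor product of a tempered representation with any unitary representation is tempered. For $0<p<1$, the function $g\mapsto p^{|g|}$ is positive definite \cite{Ha}. We denote its GNS representation by $\pi_p$ and the cyclic vector by $\Omega$.

\begin{lemma}\label{lem:power}
If $p^{2K}(d-1)<1$, then $\pi_p^{\otimes K}$ is tempered.
\end{lemma}

\begin{proof}
The vectors $\pi_p(g_1)\Omega\otimes\cdots\otimes\pi_p(g_K)\Omega$ span a dense subspace. The positive definite function of each is $O(p^{K|g|})$, hence square summable. By Godement's theorem, each generates a subrepresentation of $\lambda$.
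\end{proof}

\subsection{Signed sums of matrices}
A \textit{sign} is an element of $\{\pm1\}$. Random signs are always independent and uniform. The first result below is a form, due to Kyng, Luh and Song, of the solution \cite{MSS2} of the Kadison--Singer problem.

\begin{theorem}[\cite{KLS}]\label{thm:KS}
For every finite family of vectors $u_z\in\C^n$, there are signs $\omega_z$ such that
$\big\|\sum_z\omega_zu_zu_z^*\big\|\le4\big\|\sum_z\|u_z\|^2u_zu_z^*\big\|^{1/2}$.
\end{theorem}

\begin{theorem}[Noncommutative Khintchine inequality \cite{LP,Bu}]\label{thm:NCK}
There is an absolute constant $C$ such that, for $n\times n$ matrices $B_e$, random signs $\omega_e$, and $p\ge\max(2,\log n)$,
\[
\Big(\E\big\|\textstyle\sum_e\omega_eB_e\big\|^p\Big)^{1/p}\le C\sqrt p\,\Big(\big\|\sum_eB_eB_e^*\big\|^{1/2}+\big\|\sum_eB_e^*B_e\big\|^{1/2}\Big).
\]
\end{theorem}

The latter is usually stated for the Schatten $p$-norm. For $p\ge\log n$, that norm is within a factor $e$ of the operator norm.

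\subsection{Facts on finite graphs}
For a finite graph with degrees at most $D$ and Laplacian $\Delta$, the matrix $P=1-\Delta/(2D)$ is symmetric and stochastic, and $0\le P\le1$. An \textit{expander sequence} has bounded degree, sizes tending to infinity, and $\Delta\ge\nu$ on $\ell_2^0$ for some fixed $\nu>0$.

We use Cheeger's inequality in two forms. If every subset of $U$ has at least $\epsilon$ boundary edges per vertex, then $\Delta\ge\epsilon^2/(2D)$ on the functions supported in $U$. If this holds for all sets containing at most half of the vertices, then $\Delta\ge\epsilon^2/(2D)$ on $\ell_2^0$.

\begin{theorem}[Pyber--R\"odl--Szemer\'edi \cite{PRS}]\label{thm:PRS}
There is a constant $C_0$ such that every graph with maximum degree at most $D'\ge2$ and average degree at least $C_0\log D'$ has a nonempty $4$-regular subgraph.
\end{theorem}

We also use the Lov\'asz local lemma \cite{AS}. Consider finitely many events determined by independent variables, and write $A\sim B$ if $A\neq B$ and the two events share a variable. If there are numbers $w(A)\in[0,1)$ with $\mathbb P(A)\le w(A)\prod_{B\sim A}(1-w(B))$ for every $A$, then with positive probability none of the events occurs.

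\section{From large girth to strong convergence}\label{sec:twist}

We prove Theorem~\ref{thm:twist}. The idea is to twist many times by small angles. A small twist may create new ghosts, but they stay close to being tempered. The twist can be chosen so that it acts on all the old ghosts as tensoring with $\pi_p$, and after enough steps these become tempered. The passage from the trivial to the regular representation in small steps is reminiscent of Voiculescu's homotopy invariance of quasidiagonality \cite{Vo}.

\subsection{Ghosts see only averages}

\begin{lemma}\label{lem:KS}
Let $V$, $I$ and $Z$ be finite sets with $\sharp I\le r$. For $i\in I$ and $x\in V$, let $f_{i,x}\colon\{\pm1\}^Z\to\C$ be a function bounded by $1$ that depends only on the coordinates in a set $Z_{i,x}$ of size at most $r$. Assume that each $z\in Z$ lies in $Z_{i,x}$ for at most $r$ pairs $(i,x)$. Let $h$ be a contraction on $\ell_2(V)$ with $\|h\delta_x\|\le\delta$ for all $x$. Then there is $\omega\in\{\pm1\}^Z$ such that
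\[
\big\|\,h\operatorname{diag}\big(f_{i,x}(\omega)-\E f_{i,x}\big)_{x\in V}\,h^*\big\|\le8r^{9/2}\delta\qquad\text{for all }i\in I.
\]
\end{lemma}

\begin{proof}
Put $v_x=h\delta_x$, so that $\sum_xv_xv_x^*\le1$. Color $Z$ with $r^2$ colors so that the elements of each $Z_{i,x}$ have distinct colors. We fix the signs one color at a time and follow the conditional expectations of the $f_{i,x}$.

Let $Z'$ be the current color class. If $Z_{i,x}\cap Z'=\{z\}$, then fixing the signs in $Z'$ changes the conditional expectation of $f_{i,x}$ by $c_{i,x}\omega_z$, where $|c_{i,x}|\le1$ is determined by the earlier choices. If the intersection is empty, nothing changes.

Take two copies of $\ell_2(V)$ for each $(i,j)\in I\times\{1,\dots,r\}$, and form their direct sum. For $z\in Z'$, list the pairs $(i,x)$ with $z\in Z_{i,x}$. If the $j$-th pair is $(i,x)$, let $u_z$ have the components $v_x$ and $\overline{c_{i,x}}v_x$ in the two copies indexed by $(i,j)$. All other components of $u_z$ are zero. Then $\|u_z\|^2\le2r\delta^2$.

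A pair $(i,x)$ is listed for at most one $z\in Z'$. Hence each diagonal block of the positive matrix $\sum_zu_zu_z^*$ has norm at most $1$, and the whole matrix has norm at most $2r^2$. Theorem~\ref{thm:KS} gives signs with $\|\sum_z\omega_zu_zu_z^*\|\le8r^{3/2}\delta$.

For each $i$, the resulting change $\sum c_{i,x}\omega_zv_xv_x^*$ is the sum of $r$ off-diagonal blocks of $\sum_z\omega_zu_zu_z^*$. So it has norm at most $8r^{5/2}\delta$. Adding over the colors proves the lemma.
\end{proof}

Let $\tau_m$ act on $V_m$, with girth tending to infinity. After discarding finitely many terms, no oriented edge is its own reverse. Put
\[
\mathcal Q=\prod_m\mathbb B(\ell_2(V_m))\Big/\bigoplus_m\mathbb B(\ell_2(V_m)),
\]
and fix a faithful unital representation of $\mathcal Q$ on a Hilbert space $\cH$. A sequence $\sigma=(\sigma_m)_m$ of twists is then a unitary representation of $\Gamma$ on $\cH$, with $\|\sigma(a)\|=\limsup_m\|\sigma_m(a)\|$.

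Let $A_\sigma\subset\mathcal Q$ be the $\mathrm C^*$-algebra generated by $\sigma(\Gamma)$. By Lemma~\ref{lem:local}, the map $\sigma(g)\mapsto\lambda(g)$ extends to a surjection $\varphi\colon A_\sigma\to\Cr(\Gamma)$. Let $J_\sigma$ be its kernel. The same lemma and continuity give
\begin{equation}\label{eq:ghost}
\limsup_m\max_{x\in V_m}\|y_m\delta_x\|=\|\varphi(y)\delta_1\|\qquad\text{for }y=(y_m)_m\in A_\sigma .
\end{equation}
Thus the elements of $J_\sigma$ are ghosts.

\begin{lemma}\label{lem:perturb}
Let $\sigma$ be a sequence of twists, let $0<\eta<1$, and put $p=\cos\eta$. There is a sequence of twists $\sigma'$ such that $\|\sigma'(s)-\sigma(s)\|\le\eta$ for $s\in S$, and
\[
y\,\sigma'(g)\,y'=p^{|g|}\,y\,\sigma(g)\,y'\qquad\text{for all }g\in\Gamma\text{ and }y,y'\in J_\sigma .
\]
\end{lemma}

\begin{proof}
The ideal $J_\sigma$ is separable, so it has a strictly positive contraction $h$. Lift $h$ to positive contractions $h_m$. By \eqref{eq:ghost}, $\delta_m=\max_x\|h_m\delta_x\|$ tends to zero.

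Choose an orientation and a sign $\omega_e$ for each edge $e$ of the Schreier graph of $\tau_m$. Define $\sigma'_m$ by multiplying the phase of $\sigma_m$ by $\exp(i\eta\omega_e)$ on $e$, and by the conjugate on the reverse of $e$. Then $\|\sigma_m'(s)-\sigma_m(s)\|\le\eta$, and $\sigma_m'(g)=D_{m,g}(\omega)\sigma_m(g)$ for a diagonal unitary $D_{m,g}(\omega)$.

If $|g|$ is less than the girth, every path labelled by $g$ uses $|g|$ distinct edges. So each diagonal entry of $D_{m,g}$ depends on $|g|$ signs and has mean $p^{|g|}$. Each sign affects at most $2|g|$ entries. Thus, for $t\geq1$ less than the girth, Lemma~\ref{lem:KS} applies with $I$ the ball of radius $t$ in $\Gamma$ and $r=r(t)=2t\,\sharp I$.

Let $t_m\to\infty$ so slowly that, for large $m$, the number $t_m$ is less than the girth of $\tau_m$, and that $r(t_m)^{9/2}\delta_m\to0$. With the signs given by Lemma~\ref{lem:KS} for $t=t_m$, the elements $D_g=(D_{m,g})_m\in\mathcal Q$ satisfy $h(D_g-p^{|g|})h=0$ for every $g$. Since $J_\sigma h$ and $hJ_\sigma$ are dense in $J_\sigma$, we get $y(D_g-p^{|g|})y''=0$ for all $y,y''\in J_\sigma$. Take $y''=\sigma(g)y'$.
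\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:step}
Let $\sigma$, $\sigma'$, $\eta$ and $p$ be as in Lemma~\ref{lem:perturb}. For every unitary representation $\pi$ of $\Gamma$ and every $a\in\C[\Gamma]$,
\[
\|(\sigma'\otimes\pi)(a)\|\le\max\Big\{\|(\sigma\otimes\pi_p\otimes\pi)(a)\|,\ \|\lambda(a)\|+\eta\,\mathrm{Lip}(a)\Big\}.
\]
\end{proposition}

\begin{proof}
Let $\cH_0$ be the closed span of $J_\sigma\cH$. It is $\sigma$-invariant. The ideal $J_\sigma$ annihilates $\cH_0^\perp$, so $\sigma$ is tempered on $\cH_0^\perp$. Let $\cH_1$ be the closed span of $\sigma'(\Gamma)\cH_0$. We estimate $\sigma'\otimes\pi$ separately over the $\sigma'$-invariant subspaces $\cH_1$ and $\cH_1^\perp$.

By Lemma~\ref{lem:perturb}, $\langle\sigma'(g)\xi,\zeta\rangle=p^{|g|}\langle\sigma(g)\xi,\zeta\rangle$ for $\xi,\zeta\in\cH_0$. Hence
\[
\sigma'(g)\xi\longmapsto\sigma(g)\xi\otimes\pi_p(g)\Omega\qquad(g\in\Gamma,\ \xi\in\cH_0)
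\]
extends to an isometry that embeds $\sigma'|_{\cH_1}$ into $\sigma\otimes\pi_p$. This gives the first bound over $\cH_1$.

Now let $\xi$ be a unit vector in $\cH_1^\perp\otimes\cH_\pi$. This space is contained in $\cH_0^\perp\otimes\cH_\pi$, on which $\sigma\otimes\pi$ is tempered. Since $\|\sigma'(g)-\sigma(g)\|\le\eta|g|$, we have
\[
\|(\sigma'\otimes\pi)(a)\xi\|\le\|(\sigma\otimes\pi)(a)\xi\|+\eta\,\mathrm{Lip}(a)\le\|\lambda(a)\|+\eta\,\mathrm{Lip}(a).\qedhere
\]
\end{proof}

Because the right-hand side is a maximum, the errors do not accumulate under iteration.

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Fix $\eta\in(0,1)$, put $p=\cos\eta$, and take $K$ as in Lemma~\ref{lem:power}. Let $\sigma^{(0)}=(\tau_m)_m$, and obtain $\sigma^{(j+1)}$ from $\sigma^{(j)}$ by Lemma~\ref{lem:perturb}. Apply Proposition~\ref{prop:step} to the pair $\sigma^{(K-j-1)},\sigma^{(K-j)}$ with $\pi=\pi_p^{\otimes j}$, for $j=0,\dots,K-1$. This gives
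\[
\|\sigma^{(K)}(a)\|\le\max\Big\{\|(\sigma^{(0)}\otimes\pi_p^{\otimes K})(a)\|,\ \|\lambda(a)\|+\eta\,\mathrm{Lip}(a)\Big\}=\|\lambda(a)\|+\eta\,\mathrm{Lip}(a)
\]
for all $a$, because $\sigma^{(0)}\otimes\pi_p^{\otimes K}$ is tempered.

Enumerate the elements of $\C[\Gamma]$ with Gaussian rational coefficients as $a_1,a_2,\dots$. By taking $\eta$ small, we find for each $j$ an index $m_j$ such that, for every $m\ge m_j$, some twist of $\tau_m$ has norm at most $\|\lambda(a_i)\|+1/j$ on $a_i$ for all $i\le j$. We may assume $m_1<m_2<\cdots$. Use such a twist as $\sigma_m$ when $m_j\le m<m_{j+1}$. Then $\limsup_m\|\sigma_m(a)\|\le\|\lambda(a)\|$ for every $a_i$, and so for every $a$ by $\ell_1$-approximation. Lemma~\ref{lem:local} gives the opposite inequality.
\end{proof}

\section{From failure of property A to the free group}\label{sec:A}

We now prove Theorem~\ref{thm:main}. The implication $(\ref{c:A})\Rightarrow(\ref{c:girth})$ follows from the next proposition, since the sets $V$ in it must leave every finite part of $X$ as $g\to\infty$.

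\begin{proposition}\label{prop:girth}
Suppose that $X$ does not have property $\mathrm A$. There is $R$ such that, for every $g\geq3$, some nonempty subset $V$ of some $X^{(m)}$ carries an action of $F_2$ with displacement at most $R$ and girth greater than $g$.
\end{proposition}

\begin{proof}
Take $\epsilon$ from Theorem~\ref{thm:Elek}, and put $\kappa=1-\epsilon^2/(4D^2)$. Fix an integer $N\ge4$ with $N/2\ge C_0\log(8N)$, and then $R$ with $N\kappa^R\le1/2$.

Given $g$, let $L$ be the subgraph provided by Theorem~\ref{thm:Elek} for $K=(D+1)^{Rg}$. We may assume that $L$ is connected. Let $n$ be its number of vertices, and let $P=1-\Delta_L/(2D)$. By Cheeger's inequality, the compression of $P$ to a ball of radius $Rg$ has norm at most $\kappa$. Hence $M=P^R$ satisfies
\[
M^j(x,y)\le\kappa^{Rj}\qquad(1\le j\le g).
\]

Join each pair of distinct vertices $x,y$ of $L$ independently with probability $NM(x,y)$. The expected number of edges is at least $(N/2-1/4)n$. Given that an edge is present, each of its endpoints has degree greater than $8N$ with probability at most $1/8$, by Markov's inequality. The expected number of cycles of length at most $g$ is at most $n\sum_{j\ge3}(N\kappa^R)^j\le n/4$.

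Delete all edges at vertices of degree greater than $8N$, and one edge from each cycle of length at most $g$. In expectation, at least $\frac34(N/2-1/4)n-n/4\ge Nn/4$ edges remain. So there is a graph on the vertices of $L$ with girth greater than $g$, maximum degree at most $8N$ and average degree at least $N/2$, whose edges have length at most $R$ in $X$.

By Theorem~\ref{thm:PRS}, this graph has a $4$-regular subgraph. By Petersen's theorem, the subgraph is a union of two $2$-factors. Orienting their cycles gives the required action.
\end{proof}

For $(\ref{c:girth})\Rightarrow(\ref{c:embed})$, apply Theorem~\ref{thm:twist} to the given actions. Extend each twist $\sigma_m(a)$ by zero to $\ell_2(X^{(m)})$, and put zero at the indices outside the subsequence. The resulting sequence has bounded propagation, and its norm in $\Qu[X]$ is $\|\lambda(a)\|$. So we obtain an isometric $*$-homomorphism $\Cr(F_2)\to\Qu[X]$.

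For $(\ref{c:embed})\Rightarrow(\ref{c:A})$, let $\iota\colon\Cr(F_2)\to\Qu[X]$ be an embedding, and suppose that $X$ has property A. Put $q=\iota(1)$. The corner $q\Qu[X]q$ is nuclear by Theorem~\ref{thm:STY}. Lift $q$ to a sequence of projections $q_m\in\mathbb B(\ell_2(X^{(m)}))$. Infinitely many of them are nonzero, and an ultralimit of $\operatorname{Tr}(q_my_mq_m)/\operatorname{Tr}(q_m)$ over these indices defines a tracial state on the corner. Every tracial state on a nuclear $\mathrm C^*$-algebra is amenable, and amenability passes to the restriction to $\iota(\Cr(F_2))$. But the reduced algebra of a non-amenable group has no amenable trace (see \cite[Chapter~6]{BO} for these facts). This contradiction proves Theorem~\ref{thm:main}. \qed

\section{From expanders to strong convergence}\label{sec:expander}

A permutation has no small perturbations in norm, so Theorem~\ref{thm:expander} needs a different argument. We first find a graph of logarithmic girth that contains a Schreier graph of $\Gamma$ and, edge-disjointly, an expander. We then stir the Schreier graph by random transpositions along the expander.

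Throughout this section, $V=X^{(m)}$ has degrees at most $D$ and spectral gap at least $\nu$, where we may assume $\nu\le1$. The size $n=\sharp V$ is large, and it is even if $l>0$. Constants depend only on $D$, $\nu$ and $d$. We write $\Pi$ for the projection onto $\ell_2^0(V)$.

\subsection{A skeleton of logarithmic girth}

\begin{proposition}\label{prop:skeleton}
There are constants $R$ and $c_0>0$, and a simple graph $G$ on $V$ of girth greater than $g=\lfloor c_0\log n\rfloor$, with the following properties. The edges of $G$ have length at most $R$ in $X^{(m)}$. The graph $G$ is the edge-disjoint union of the Schreier graph of an action $\tau$ of $\Gamma$ on $V$ and a graph $Y$. Every $U\subset V$ with $\sharp U\le n/2$ has at least $\sharp U/2$ boundary edges in $Y$.
\end{proposition}

\begin{proof}
Put $q=k+l+1$ and $\kappa=1-\nu/(2D)$. For an integer $R\ge2$, put
\[
M=P^R,\qquad\mu=\kappa^R,\qquad\beta=(D+1)^R,\qquad N=5\log(64eq\beta^6).
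\]
Then $\|M\Pi\|\le\mu$, and balls of radius $R$ have at most $\beta$ points. Since $N=O(R)$, we can fix $R$ so that $2eqN\mu\le1/4$ and $3\mu\le1/40$. Let $c_0=1/\log(1/\mu)$, so that $1/n\le\mu^j$ for $j\le g$.

For each of $q$ colors and each ordered pair $x\neq y$, draw an arc from $x$ to $y$ independently with probability $NM(x,y)$. For a fixed color, let $\mathcal N^+(U)$ and $\mathcal N^-(U)$ be the sets of out-neighbors and in-neighbors of $U$. We claim that, with positive probability, the underlying multigraph of all arcs has no cycle of length between $2$ and $g$, and
\begin{equation}\label{eq:exp}
\sharp\mathcal N^\pm(U)>\min(3\,\sharp U,\ 3n/4)\qquad\text{for each color and each }U\neq\emptyset.
\end{equation}

Call $U$ \textit{linked} if it is connected when points at distance at most $2R$ are joined. The linked components of a set have disjoint neighborhoods, so it suffices to prove \eqref{eq:exp} for linked sets. A given point lies in at most $(4\beta^2)^u$ linked sets of size $u$.

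Suppose that \eqref{eq:exp} fails for a set $U$ of size $u$. Then its neighborhood is one of at most $\beta^{3u}$ sets $W$, each of size at most $\min(3u,3n/4)$. For each of them,
\[
\sum_{x\in U,\ y\notin W,\ y\neq x}M(x,y)\ge u-\Big(\frac{u\,\sharp W}n+\mu\sqrt{u\,\sharp W}\Big)-u\Big(\mu+\frac1n\Big)\ge\frac u5 .
\]
So the failure has probability at most $(\beta^3e^{-N/5})^u$. Next, the probabilities of the possible cycles of length $j\le g$ through a point $x$ sum to at most
\[
(2qN)^jM^j(x,x)\le2(2qN\mu)^j .
\]

For a bad event $A$, let $V(A)$ be the corresponding linked set or the vertex set of the cycle, and put $w(A)=e^{\sharp V(A)}\mathbb P(A)$. By the choice of $N$ and $R$, the sum of $w(A)$ over the events with $x\in V(A)$ is at most $1/(4\beta)$ for linked sets, and at most $1/4$ for cycles. If $B\sim A$, then $V(B)$ meets the $R$-neighborhood of $V(A)$. If moreover $B$ is a cycle event, then $V(B)$ meets $V(A)$. Hence $\sum_{B\sim A}w(B)\le\sharp V(A)/2$, and $\prod_{B\sim A}(1-w(B))\ge e^{-\sharp V(A)}$. The local lemma proves the claim.

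Let $Y$ be the underlying graph of the first color. It has the required expansion by \eqref{eq:exp}.

Each of the next $k$ colors contains a permutation of $V$, by Hall's theorem. Indeed, if $\sharp U\le3n/4$, then $\sharp\mathcal N^+(U)\ge\sharp U$ by \eqref{eq:exp}. If $\sharp U>3n/4$, then $W=V\setminus\mathcal N^+(U)$ satisfies $\mathcal N^-(W)\subset V\setminus U$, and \eqref{eq:exp} gives $\sharp W\le n-\sharp U$.

Each of the last $l$ colors contains a perfect matching, by Tutte's theorem. Indeed, $n$ is even, so otherwise the removal of some set $U_0$ would leave $j\ge2$ components with $j>\sharp U_0$. Then $\sharp U_0<n/2$. The union $U$ of the $\lfloor j/2\rfloor$ smallest components satisfies $\sharp U_0\le2\,\sharp U$ and $\sharp U\le(n-\sharp U_0)/2$. Since $\mathcal N^+(U)\subset U\cup U_0$, this contradicts \eqref{eq:exp}.

These permutations and matchings define $\tau$.
\end{proof}

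Label the oriented edge of $G$ from $x$ to $\tau(s)x$ by $s$, and label the edges of $Y$ by $1\in\Gamma$. The \textit{label} of a walk is the product of the labels of its edges, with later edges on the left. A closed walk of length at most $g$ lies in a tree, and therefore
\begin{equation}\label{eq:label}
\text{every closed walk in $G$ of length at most $g$ has label $1$.}
\end{equation}

\subsection{Stirring}
The graph $Y$ has degrees at most $\beta$, so it is the union of $K\le2\beta$ matchings. For an edge $e=\{x,y\}$, let $Q_e$ be the projection onto $\C(\delta_x-\delta_y)$. The \textit{layer} associated with a matching $\mathcal M$ is the random involution
\[
\Big(1-\sum_{e\in\mathcal M}Q_e\Big)+\sum_{e\in\mathcal M}\omega_eQ_e .
\]
It exchanges the endpoints of $e$ when $\omega_e=-1$. Its mean is the projection in parentheses. Note that $\sum_{e\in\mathcal M}Q_e\le\Pi$.

\begin{lemma}\label{lem:sweep}
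There are a constant $H$ and a product $\rho$ of $H$ independent layers such that $\bar\rho=\E\rho$ satisfies $\|\bar\rho\,\Pi\|\le1/d$.
\end{lemma}

\begin{proof}
Let $E_1,\dots,E_K$ be the means of the layers of the $K$ matchings. Let $f\in\ell_2^0(V)$ be a unit vector, and put $f_{K+1}=f$ and $f_j=E_jf_{j+1}$. Then
\[
\vartheta:=1-\|f_1\|^2=\sum_j\|f_{j+1}-f_j\|^2,
\]
so $\|(1-E_j)f\|^2\le\|f-f_j\|^2\le K\vartheta$. By Cheeger's inequality,
\[
K^2\vartheta\ge\sum_j\|(1-E_j)f\|^2=\tfrac12\langle\Delta_Yf,f\rangle\ge\frac1{16\beta}.
\]
So $\|E_1\cdots E_K\Pi\|$ is bounded away from $1$. Repeat the $K$ layers a bounded number of times.
\end{proof}

Take independent copies $\rho_s$ of $\rho$ for $s\in S$, and define
\[
\sigma(s)=\rho_s\,\tau(s)\,\rho_{s^{-1}}^{-1},\qquad\bar\sigma(s)=\bar\rho\,\tau(s)\,\bar\rho^{\,*}.
\]
Since $\sigma(s^{-1})=\sigma(s)^{-1}$, this gives a random action $\sigma$ of $\Gamma$ on $V$. Also $\|\bar\sigma(s)\Pi\|\le d^{-2}$. All these matrices are doubly stochastic, so they commute with $\Pi$.

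A word $w$ of length $t$ moves each point along a walk in $G$ with label $w$ and length at most $(2H+1)t$. Put $T=\lfloor(g-1)/(4H+2)\rfloor$, which is comparable to $\log n$. For every choice of signs, $\sigma$ has displacement at most $(2H+1)R$ and, by \eqref{eq:label}, girth greater than $T$.

\subsection{A Haagerup inequality}
Put $p=\log n$. For a random matrix $F$, write $\|F\|_{L_p}=(\E\|F\|^p)^{1/p}$. The following lemma is a variant of the one-block decoupling inequality of O'Donnell and Zhao \cite{OZ}. It matters that the constant is polynomial in the degree.

\begin{lemma}\label{lem:decouple}
Let $\omega=(\omega_z)_{z\in Z}$ be random signs, and let $\omega'$ be an independent copy. For $e$ in a subset of $Z$, let $B_e$ be a matrix-valued polynomial in $\omega$ of degree at most $r$ that does not depend on $\omega_e$. Then
\[
\big\|\textstyle\sum_e\omega_eB_e\big\|_{L_p}\le2(r+1)^2\,\big\|\sum_e\omega'_eB_e\big\|_{L_p}.
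\]
\end{lemma}

\begin{proof}
Write the $B_e$ in multilinear form. For $x\in[0,1]$, let $B_e^x$ be obtained from $B_e$ by multiplying each monomial of degree $j$ by $x^j$. Put $\Psi(x)=(1-x)\sum_e\omega_eB_e^x$.

Let $I\subset Z$ contain each element independently with probability $1-x$, and let $\E_I$ denote averaging over the signs in $I$. Since $B_e$ does not involve $\omega_e$, the average over $I$ of $\sum_{e\in I}\omega_e\E_IB_e$ is $\Psi(x)$. For fixed $I$, this sum has the same law as $\sum_{e\in I}\omega'_e\E_IB_e$, which is a conditional expectation of $\sum_e\omega'_eB_e$. Hence
\[
\|\Psi(x)\|_{L_p}\le\big\|\textstyle\sum_e\omega'_eB_e\big\|_{L_p}\qquad(0\le x\le1).
\]
Now $\Psi$ is a polynomial in $x$ of degree at most $r+1$, and $\Psi'(1)=-\sum_e\omega_eB_e$. Markov's inequality for the derivative of a polynomial on $[0,1]$, applied after composing with a linear functional, finishes the proof.
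\end{proof}

Let $\Lambda(t)$ be the least constant such that
\[
\|\sigma(b)\Pi\|_{L_p}\le\Lambda(t)\|b\|_2
\]
for all $b\in\C[\Gamma]$ supported on a sphere of radius at most $t$. Thus $\Lambda(0)=1$, and $\Lambda$ is nondecreasing.

\begin{proposition}\label{prop:haagerup}
There is a constant $C$ such that $\Lambda(t)\le Ct^2\sqrt p\,\Lambda(\lfloor t/2\rfloor)$ for $1\le t\le T$. Consequently, $\log\Lambda(T)=O((\log\log n)^2)$.
\end{proposition}

\begin{proof}
Let $b$ be supported on the sphere of radius $t$. Write a reduced word of length $t$ as $w=us_1\cdots s_J$, with $|u|=\lfloor t/2\rfloor$ and $J=\lceil t/2\rceil$. Then
\begin{align*}
\sigma(w)={}&\sigma(u)\bar\sigma(s_1)\cdots\bar\sigma(s_J)\\
&+\sum_{j=0}^{J-1}\sigma(u)\bar\sigma(s_1)\cdots\bar\sigma(s_j)\big(\sigma(s_{j+1})-\bar\sigma(s_{j+1})\big)\sigma(s_{j+2}\cdots s_J).
\end{align*}
The first terms contribute at most $d^{-2J}\|b\|_1\le\|b\|_2$ to $\|\sigma(b)\Pi\|$.

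For the other terms, fix $j$ and the middle word $\mathbf s=s_1\cdots s_{j+1}$. Put $b_{\mathbf s}(u,v)=b(u\mathbf sv)$, where $|u|=\lfloor t/2\rfloor$ and $|v|=J-j-1\le\lfloor t/2\rfloor$. Telescope $\sigma(s_{j+1})-\bar\sigma(s_{j+1})$ over its $2H$ layers, replacing them by their means from left to right. The contribution of $\mathbf s$ becomes a sum of $2H$ terms of the form
\[
F=\sum_{e\in\mathcal M}\omega_eB_e,\qquad B_e=\sum_{u,v}b_{\mathbf s}(u,v)\,\sigma(u)\,A\,Q_e\,A'\,\sigma(v).
\]
Here the $\omega_e$ are the signs of one layer. The matrix $A$ is deterministic and doubly stochastic, with $\|A\Pi\|\le d^{-2j}$, and $A'$ is a random permutation matrix. The nonzero entries of $A$ correspond to walks that all have the same label, and likewise for $A'$. All closed walks considered below have length at most $(4H+2)t+1\le g$.

\smallskip
\textit{Decoupling.} The polynomial $B_e$ has degree at most $2Ht$. We check that it does not depend on $\omega_e$. Expand an entry of $\sigma(u)AQ_eA'\sigma(v)$, for $u\mathbf sv$ reduced, as a sum over walks. Each layer contributes a factor that depends only on the sign of the edge of that layer at the current vertex.

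The sign $\omega_e$ belongs to one of the $\rho_s$. In the factorization of $\sigma(u\mathbf sv)$, two occurrences of $\rho_s^{\pm1}$ are separated by at least one factor $\tau(s')$, because the word is reduced. So if $\omega_e$ occurred in the weight of a walk, the walk would visit an endpoint of $e$ twice, reading a nonempty subword of $u\mathbf sv$ in between. Closing up along $e$ if necessary, we would contradict \eqref{eq:label}.

Lemma~\ref{lem:decouple}, followed by Theorem~\ref{thm:NCK} conditionally on $\omega$, now gives
\begin{equation}\label{eq:F}
\|F\|_{L_p}\le C_1t^2\sqrt p\,\Big(\big\|\textstyle\sum_eB_eB_e^*\big\|_{L_{p/2}}^{1/2}+\big\|\sum_eB_e^*B_e\big\|_{L_{p/2}}^{1/2}\Big).
\end{equation}

\textit{The two variances.} Put $L_v=\sum_ub_{\mathbf s}(u,v)\sigma(u)$ and $R_u=\sum_vb_{\mathbf s}(u,v)\sigma(v)$. For $v\neq v'$ and $u\neq u'$, we have
\[
Q_eA'\sigma(v)\sigma(v')^*A'^*Q_e=0,\qquad Q_eA^*\sigma(u)^*\sigma(u')AQ_e=0.
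\]
Indeed, a nonzero entry would give a closed walk whose label is conjugate to $vv'^{-1}$ or to $u^{-1}u'$, contrary to \eqref{eq:label}. Using $\sum_eQ_e\le\Pi$ and $Q_eA^*AQ_e\le d^{-4j}Q_e$, we obtain
\begin{align*}
\sum_eB_eB_e^*&=\sum_vL_vA\Big(\sum_eQ_e\Big)A^*L_v^*\le d^{-4j}\sum_v\|L_v\Pi\|^2,\\
\sum_eB_e^*B_e&=\sum_uR_u^*A'^*\Big(\sum_eQ_eA^*AQ_e\Big)A'R_u\le d^{-4j}\sum_u\|R_u\Pi\|^2 .
\end{align*}
By Minkowski's inequality, both right-hand sides have $L_{p/2}$-norm at most
\[
d^{-4j}\Lambda(\lfloor t/2\rfloor)^2\|b_{\mathbf s}\|_2^2.
\]
So \eqref{eq:F} yields
\[
\|F\|_{L_p}\le2C_1t^2\sqrt p\;d^{-2j}\,\Lambda(\lfloor t/2\rfloor)\,\|b_{\mathbf s}\|_2 .
\]

\textit{Summation.} For fixed $j$, the Cauchy--Schwarz inequality gives $\sum_{\mathbf s}\|b_{\mathbf s}\|_2\le d^{(j+1)/2}\|b\|_2$. Also $\sum_jd^{-2j}d^{(j+1)/2}\le2\sqrt d$. Summing over the $2H$ layers, over $\mathbf s$ and over $j$ proves the required bound for the sphere of radius $t$. The bound is increasing in $t$, so the recursion follows. Iterating it gives $\Lambda(T)\le(CT^2\sqrt p)^{1+\log_2T}$, and both $T$ and $p$ are $O(\log n)$.
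\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
Let $a\ne0$ be supported in the ball of radius $r$, where $1\le r\le T/2$. Put $j=\lfloor T/(2r)\rfloor$ and $b=(a^*a)^j$. Then $b$ is supported on $T+1$ spheres, and $\|b\|_2\le\|\lambda(a)\|^{2j}$. By Markov's inequality, with probability at least $1-e^{-p}=1-1/n$,
\[
\|\sigma(a)\Pi\|^{2j}=\|\sigma(b)\Pi\|\le e\,(T+1)\,\Lambda(T)\,\|\lambda(a)\|^{2j}.
\]
By Proposition~\ref{prop:haagerup}, this implies
\begin{equation}\label{eq:rate}
\|\sigma(a)\Pi\|\le\|\lambda(a)\|\exp\Big(\frac{C_2\,r\,(\log\log n)^2}{\log n}\Big).
\end{equation}

Enumerate the nonzero elements with Gaussian rational coefficients, starting with $a_1=\sum_{s\in S}s$. Let $\sigma_m$ be an outcome for which \eqref{eq:rate} holds for all those among $a_1,\dots,a_{n-1}$ that are supported in the ball of radius $T/2$. By approximation, $\limsup_m\|\sigma_m(a)\Pi\|\le\|\lambda(a)\|$ for every $a$.

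The lower bound follows as in Lemma~\ref{lem:local}, since $\Pi$ moves the test vector $\sigma_m(b)\delta_x$ by at most $\|b\|_1n^{-1/2}$. The eigenvalue bound is \eqref{eq:rate} for $a_1$, as $\|\lambda(a_1)\|=2\sqrt{d-1}$.

Finally, the norm of $\sigma(a)$ in $\Qu[X]$ is $\max\{|\sum_ga(g)|,\|\lambda(a)\|\}$. Since $\Gamma$ is not amenable, the completion of $\C[\Gamma]$ in this norm is $\C\oplus\Cr(\Gamma)$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection*{The role of the twist}
An action on a finite set has an invariant vector, so the twist in Theorem~\ref{thm:twist} cannot be omitted. Nor can it be chosen at random. If $V_m$ consists of sufficiently many copies of one Schreier graph, then independent uniform phases are, with high probability, almost trivial on one of the copies.

Since $F_2$ is residually finite, Section~\ref{sec:twist} also gives another proof of the theorem of \cite{HT} that $\Cr(F_2)$ embeds into a quotient $\prod_m\mathbb M_{n_m}/\bigoplus_m\mathbb M_{n_m}$. Its only deep ingredient is Theorem~\ref{thm:KS}.

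\subsection*{A characterization of expanders}
Suppose that $F_2$ acts on $X^{(m)}$ with bounded displacement. Each edge of the Schreier graph can be replaced by a path of bounded length in $X^{(m)}$, and each edge of $X^{(m)}$ lies on boundedly many of these paths. So a Poincar\'e inequality for the Schreier graphs, with values in any metric space, passes to $X^{(m)}$ with a bounded loss.

For real-valued functions, this gives the converse of Theorem~\ref{thm:expander}. A sequence of connected graphs of bounded degree and growing size is an expander sequence if and only if it carries actions of $F_2$ of bounded displacement that converge strongly on $\ell_2^0$.

For a general metric space $\mathcal Y$, it shows that an optimal linear spectral gap is of no help with nonlinear ones. If every asymptotically Ramanujan sequence of $4$-regular graphs of logarithmic girth is an expander with respect to $\mathcal Y$, then so is every expander sequence.

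\subsection*{What is not proved}
The phases in Theorem~\ref{thm:twist} are complex, and our proof does not give real signs or a rate of convergence. The graphs in Theorem~\ref{thm:expander} lie in a bounded power of $X^{(m)}$, not in $X^{(m)}$ itself, and they meet the Ramanujan bound only asymptotically. They are Schreier graphs even when the $X^{(m)}$ are Cayley graphs. In particular, we do not obtain finite quotients of $F_2$ all of whose nontrivial irreducible representations converge strongly.

\end{document}
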